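\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{utheorem}{Theorem}
\newtheorem*{ucorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\F{\mathcal{F}}
\newcommand\Pur{\mathcal{P}}
\newcommand\GL{\mathrm{GL}}
\newcommand\GSp{\mathrm{GSp}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\GSpin{\mathrm{GSpin}}
\newcommand\Sh{\mathrm{Sh}}
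\newcommand\WD{\mathrm{WD}}
\newcommand\St{\mathrm{St}}
\newcommand\Frob{\mathrm{Frob}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\title[Weight and monodromy for Shimura varieties]{The weight-monodromy conjecture for Siegel modular varieties and for Shimura varieties of types $A$, $B$ and $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's weight-monodromy conjecture for the intersection cohomology of Siegel modular varieties, and more generally of all Shimura varieties of types $A$, $B$ and $C$. The level and the automorphic coefficients are arbitrary, and so is the place, which may divide $\ell$. The conjecture follows for the compact Shimura varieties of these types, and for smooth projective toroidal compactifications of the non-compact ones and of their Kuga families.

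The main tools are the congruence relation at split good primes, weak transfer to general linear groups, Caraiani's purity theorem, and Pink's theorem on the boundary. No integral model at the bad place is needed, and no multiplicity formula.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This article starts from Morel's work \cite{M} on the intersection cohomology of Siegel modular varieties. She computes the traces of Frobenius at good places, in the form conjectured by Kottwitz \cite{K}, with a view to the zeta function. These traces determine a Galois representation only up to semisimplification. The local factor at a bad place depends on the monodromy operator, which semisimplification may alter and which no trace detects. As Rapoport explained in \cite{R}, what is needed to recover it is Deligne's weight-monodromy conjecture \cite{D1}. Our aim is to prove this conjecture for Siegel modular varieties, and for a much larger class of Shimura varieties.

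The method is global. Let $\sigma$ be the semisimplification of a Hecke eigenspace in the interior cohomology. We do not try to identify $\sigma$. Transfer to $\GL_N$ attaches to the Hecke eigenvalues an auxiliary Galois representation $\rho$, which is pure at every place by Caraiani's theorem. The congruence relation at good primes forces $\End(\sigma)$ to occur in tensor constructions on $\rho$. Hence $\End(\sigma)$ is pure at every place, and then so is $\sigma$. The rest of the cohomology comes from the boundary and is handled by induction.

We say that a Shimura datum $(G,X)$ is \emph{of type $ABC$} if every simple factor of $G^{ad}_\C$ is of type $A$, $B$ or $C$. The main result is Theorem \ref{th:main}:

\begin{utheorem}
Let $(G,X)$ be a Shimura datum of type $ABC$, for example the Siegel datum for $\GSp_{2n}$. Let $K\subset G(\A_f)$ be neat, let $\ell$ be a prime, and let $\F(V)$ be the $\ell$-adic automorphic sheaf, of weight $w$, attached to an irreducible algebraic representation $V$. Let $IH^i$ be the $i$-th intersection cohomology group of the Baily--Borel compactification of $\Sh_K$ with coefficients in $\F(V)$.

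Then at every finite place $v$ of the reflex field, including those above $\ell$, the Weil--Deligne representation of $IH^i$ is pure of weight $i+w$. That is, the Frobenius eigenvalues on the $j$-th graded piece of its monodromy filtration have weight $i+w+j$.

Moreover, every irreducible subquotient of $H^i_c(\Sh_K,\F(V))$ or of $H^i(\Sh_K,\F(V))$ is pure at every finite place.
\end{utheorem}

The notation is explained in \ref{ss:pure} and \ref{ss:good}. Let us say what the proof depends on. For Siegel modular varieties it needs only published results (Remark \ref{rem:siegel}). In general we also use two recent preprints: \cite{DHKZ} for the congruence relation, and \cite{HD} for the weighted fundamental lemma, on which the stabilization of the trace formula rests. We do not treat the types $D$, $E_6$ and $E_7$; Remark \ref{rem:D} explains the obstruction in type $D$. We make no claim about semisimplicity or about independence of $\ell$.

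The theorem implies that the good-place traces computed in \cite{M} determine the local factors of $IH^i$ at all places (Corollary \ref{cor:factors}). The proof also gives the conjecture in its original form for many smooth projective varieties (Corollary \ref{cor:toroidal}):

\begin{ucorollary}
Let $Z$ be a compact Shimura variety of type $ABC$ and neat level, or a smooth projective toroidal compactification of a pure or mixed Shimura variety of type $ABC$. For example, $Z$ may compactify a Siegel modular variety, or a fibre power of the universal abelian scheme over it. Then the weight-monodromy conjecture holds for $H^i(Z_{\Qb},\Q_\ell)$, for every $i$, every $\ell$ and every finite place.
\end{ucorollary}

In mixed characteristic, the conjecture is known for surfaces (\cite{RZ}, with de Jong's alterations), for varieties uniformized by a Drinfeld space \cite{I}, and for complete intersections in toric varieties \cite{Sc}. For certain unitary Shimura varieties that have signature $(1,n-1)$ at one or two places and are definite at the others, purity was obtained from the geometry of the bad reduction by Taylor--Yoshida \cite{TY}, Boyer \cite{Bo} and Caraiani \cite{C1,C2}. Caraiani's results are the source of all the purity in this article.

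The closest precedent for our argument is that of Blasius \cite{Bl}, who deduced the conjecture for quaternionic Shimura varieties from a global description of their cohomology. One can argue in the same way on any piece of cohomology for which Kottwitz's description is known, such as those studied in \cite{KS} and \cite{T}. The new point here is that such a description is unnecessary. The idea of reading the congruence relation on the Zariski closure of the Galois group comes from work on semisimplicity by Boston--Lenstra--Ribet \cite{BLR}, Nekov\'a\v{r} \cite{N} and Lee \cite{Le2}. Ito and Zou \cite{IZ} recently used monodromy groups to propagate purity on hyper-K\"ahler varieties.

Here is the plan. Section \ref{s:purity} contains the purity criterion. Section \ref{s:shimura} introduces a class of sheaves that is stable under passage to the boundary. Section \ref{s:galois} constructs the auxiliary representations $\rho$. Section \ref{s:main} proves the theorem, and Section \ref{s:appl} gives applications. The appendix contains two lemmas that are needed only in type $B$.

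\medskip

Throughout, we fix a prime $\ell$, an isomorphism $\Ql\simeq\C$ and an embedding $\Qb\subset\C$. \'Etale cohomology is always taken over $\Qb$. We write $\Gal_k$ for the absolute Galois group of $k$ and $\Frob_v$ for a geometric Frobenius.

\section{Purity}\label{s:purity}

The aim of this section is to give a criterion for purity at every place whose hypotheses involve only Frobenius elements at good places.

\subsection{Notation and reminders}\label{ss:pure}

Let $D=(r,N)$ be a Weil--Deligne representation of a local field whose residue field has $q$ elements, and let $\Phi$ be a lift of the geometric Frobenius. A number has \emph{weight $m$} if it is algebraic and all its complex absolute values equal $q^{m/2}$. Let $D_m$ be the sum of the generalized eigenspaces of $r(\Phi)$ for the eigenvalues of weight $m$. Then $ND_m\subset D_{m-2}$.

We say that $D$ is \emph{pure of weight $w\in\Z$} if $D=\bigoplus_{m\in\Z}D_m$ and $N^j:D_{w+j}\to D_{w-j}$ is bijective for all $j\geq0$. This is equivalent to the condition on the monodromy filtration stated in the introduction.

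Purity is unaffected by Frobenius semisimplification and by finite extension of the local field. It passes to direct summands, duals and tensor products. A pure Frobenius-semisimple representation of given weight is determined by $r$. For these facts see \cite[\S1]{TY}. By the five lemma, an extension of two pure representations of weight $w$ is pure of weight $w$.

Let $\St_a(\alpha)$ be the representation of dimension $a$ on which inertia acts trivially, $N$ has a single Jordan block, and $\Phi$ has the eigenvalues $\alpha q^{(a-1)/2-j}$, $0\leq j<a$. It is pure of weight $w$ if and only if $\alpha$ has weight $w$. The product $\St_a(\alpha)\otimes\St_b(\beta)$ is a direct sum of representations $\St_c(\alpha\beta)$.

Let $k$ be a number field. A \emph{representation} of $\Gal_k$ is a continuous representation on a finite-dimensional $\Ql$-vector space, unramified almost everywhere. We call it \emph{de Rham} if it is de Rham at all places above $\ell$. For every finite place $v$, there is an exact tensor functor $\WD_v$ from de Rham representations to Weil--Deligne representations. It is due to Grothendieck if $v\nmid\ell$ and to Fontaine if $v\mid\ell$.

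\begin{definition}
A representation $V$ of $\Gal_k$ is \emph{everywhere pure of weight $w$} if it is de Rham and $\WD_v(V)$ is pure of weight $w$ for every finite place $v$. We denote by $\Pur$ the class of representations all of whose Jordan--H\"older constituents are everywhere pure, possibly of different weights.
\end{definition}

\begin{lemma}\label{lem:P}
\begin{enumerate}
\item[(i)] The class $\Pur$ is stable under subquotients, extensions, duals and tensor products.
\item[(ii)] Let $k'/k$ be finite. A representation of $\Gal_k$ is in $\Pur$ if and only if its restriction to $\Gal_{k'}$ is. Induction from $\Gal_{k'}$ to $\Gal_k$ preserves $\Pur$.
\item[(iii)] Every de Rham character is in $\Pur$.
\item[(iv)] Let $V\in\Pur$ be de Rham. Suppose that its Frobenius eigenvalues at almost all places have weight $w$. Then $V$ is everywhere pure of weight $w$.
\end{enumerate}
\end{lemma}

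\begin{proof}
In (i), only tensor products need an argument. The tensor product of two irreducible representations is semisimple, by Chevalley's theorem. Its constituents are therefore direct summands, and inherit purity.

In (ii), the restriction of an irreducible $V$ is semisimple, so restriction preserves $\Pur$ for the same reason. For the converse we may assume that $k'/k$ is Galois and $V$ irreducible. The constituents of $V|_{\Gal_{k'}}$ are then conjugate under $\Gal_k$. If they are everywhere pure, they all have the same weight, so $V$ is everywhere pure. An induced representation becomes a sum of conjugates over a Galois closure, which gives the last assertion.

Point (iii) holds because a de Rham character comes from an algebraic Hecke character. In (iv), all the constituents of $V$ have weight $w$, and purity of weight $w$ is stable under extensions.
\end{proof}

By (ii), we may enlarge the number field whenever convenient, and we shall often leave it unspecified.

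\subsection{A purity criterion}

\begin{proposition}\label{prop:criterion}
Let $\sigma$ and $\rho$ be semisimple representations of $\Gal_k$, with $\rho\in\Pur$. Assume that:
\begin{enumerate}
\item[(a)] $\sigma$ is de Rham, and its Frobenius eigenvalues at almost all places have weight $w$;
\item[(b)] for $v$ in a set of places of density one, every quotient of two eigenvalues of $\sigma(\Frob_v)$ is an eigenvalue of $\rho(\Frob_v)$.
\end{enumerate}
Then $\sigma$ is everywhere pure of weight $w$.
\end{proposition}

\begin{proof}
Let $L$ be the Zariski closure of the image of $\Gal_k$ in $\GL(\rho)\times\GL(\End\sigma)$. It has a faithful semisimple representation, so its identity component is reductive. Put $e=\dim\End\sigma$, and consider the following condition on a pair $(g_1,g_2)$: the characteristic polynomial of $g_2$ divides the $e$-th power of that of $g_1$. Both polynomials are monic, so the condition is Zariski closed. It holds at the Frobenius elements of (b). By the \v{C}ebotarev density theorem, it holds on all of $L$.

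Let $U$ be the kernel of $L\to\GL(\rho)$. The condition shows that every element of $U$ is unipotent. So $U$ is a normal unipotent subgroup of $L$, and hence is trivial. Thus $\rho$ is a faithful representation of $L$, and every irreducible representation of $L$ is a summand of some $\rho^{\otimes a}\otimes(\rho^\vee)^{\otimes b}$. It follows that $\End\sigma\in\Pur$. By (a) and Lemma \ref{lem:P}(iii) and (iv), $\End\sigma$ is everywhere pure of weight $0$, and $\det\sigma$ is everywhere pure of weight $nw$, where $n=\dim\sigma$.

Now let $v$ be any finite place. After a finite extension of $k_v$ and Frobenius semisimplification, we can write
\[\WD_v(\sigma)=\bigoplus_i\St_{a_i}(\alpha_i).\]
For all $i$ and $j$, some $\St_c(\alpha_i/\alpha_j)$ is a direct summand of the endomorphisms of this representation. So $\alpha_i/\alpha_j$ has weight $0$. The determinant shows that $\prod_j\alpha_j^{a_j}$ has weight $nw$. Therefore
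\[\alpha_i^n=\prod_j\alpha_j^{a_j}\cdot\prod_j(\alpha_i/\alpha_j)^{a_j}\]
has weight $nw$, and each $\alpha_i$ has weight $w$.
\end{proof}

\section{Shimura varieties and their boundary}\label{s:shimura}

\subsection{The groups and the Shimura data}\label{ss:data}

Let $(H,D)$ be a connected Shimura datum of type $ABC$, with $H$ semisimple and simply connected over $\Q$. We allow $H=1$. An \emph{arithmetic variety} for $(H,D)$ is a quotient $Y=\Delta\backslash D$, where $\Delta\subset H^{ad}(\Q)^+$ is a neat arithmetic subgroup containing the image of a congruence subgroup of $H(\Q)$. If $\Gamma\subset H(\Q)$ is a neat congruence subgroup, we put $Y_\Gamma=\Gamma\backslash D$. A \emph{covering} is a finite \'etale map $\Delta'\backslash D\to\Delta\backslash D$ between arithmetic varieties.

Every geometric component of a Shimura variety of type $ABC$ and neat level is an arithmetic variety. Arithmetic varieties, coverings and special points are defined over $\Qb$, in a way that depends only on the connected datum \cite[2.7]{D2}.

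We attach to $(H,D)$ an auxiliary Shimura datum $(G,X)$ with $G^{der}=H$ and $D\subset X$. Suppose first that $H$ is $\Q$-simple. Then $H=\Res_{F/\Q}H_0$, with $F$ totally real and $H_0$ absolutely almost simple.

\begin{itemize}
\item In type $A_n$ with $n\geq2$, $H_0$ is the special unitary group of a central simple algebra with involution over a totally imaginary quadratic extension $E$ of $F$. We take for $G$ the group of unitary similitudes with rational multiplier, with its PEL datum. We let $H^\flat$ be the unitary group over $F$.
\item In type $B_n$ with $n\geq 3$, or $C_n$ with $n\geq1$, we take a datum of Hodge type such that $G^{der}=H$ and the centre of $G$ is a torus. One exists by \cite[2.3.10]{D2} and \cite[Lemma 4.6.22]{KP}. For $H=\Sp_{2n}$ we take $G=\GSp_{2n}$. We put $H^\flat=H_0$, and we choose a totally imaginary quadratic extension $E$ of $F$.
\end{itemize}

In both cases $(G,X)$ is of Hodge type, the centre of $G$ is a torus, and $\Res_{F/\Q}H^\flat\subset G$. For general $H$, we take the product of the data attached to the $\Q$-simple factors. If $K\subset G(\A_f)$ is neat, the neutral component of $\Sh_K(G,X)$ is $Y_\Gamma$ with $\Gamma=H(\Q)\cap K$. These $\Gamma$ are cofinal among the congruence subgroups of $H(\Q)$.

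\subsection{Good sheaves}\label{ss:good}

Let $(G',X')$ be any Shimura datum. Let $G'^c$ be the quotient of $G'$ by the smallest central $\Q$-torus such that the connected centre of the quotient has the same rank over $\Q$ and over $\R$. For the auxiliary groups of \ref{ss:data} we have $G^c=G$.

An algebraic representation $V$ of $G'^c$ over $\Ql$ defines a lisse \emph{automorphic sheaf} $\F(V)$ on the Shimura varieties of neat level. By the reciprocity law, its stalk at a special point is, over a finite extension, a sum of characters coming from algebraic Hecke characters. If $V$ is irreducible, all these characters have the same weight $w$, which is determined by the action of the weight cocharacter on $V$. We call $w$ the weight of $\F(V)$.

\begin{definition}\label{def:good}
Let $Y$ be an arithmetic variety for $(H,D)$, and let $\F$ be a lisse $\Ql$-sheaf on a model of $Y$ over a number field. We say that $\F$ is \emph{good} if:
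\begin{enumerate}
\item[(a)] for some covering $Y_\Gamma\to Y$, the Jordan--H\"older constituents of the monodromy representation of $\Gamma$ are restrictions of algebraic representations of $H$;
\item[(b)] the stalk of $\F$ at every special point is in $\Pur$.
\end{enumerate}
\end{definition}

Automorphic sheaves are good. Good sheaves are stable under lisse subquotients, extensions and tensor products; recall that $\Gamma$ is Zariski dense in $H$, by Borel's density theorem. A sheaf is good if and only if its inverse image by a covering is good.

Direct images by coverings also preserve goodness. Indeed, on a small enough $Y_\Gamma$, the direct image of $\F$ becomes a sum of translates of $\F$ by elements of $H^{ad}(\Q)^+$. These elements preserve congruence subgroups, algebraic representations and special points.

\begin{lemma}\label{lem:structure}
Let $\F$ be a good sheaf on $Y$, and let $G$ be the auxiliary group of \ref{ss:data}. On some covering $Y_\Gamma\to Y$, and over some number field, $\F$ is a successive extension of sheaves $M\otimes\F(V)$. Here $V$ is an irreducible algebraic representation of $G$, and $M\in\Pur$ is viewed as a geometrically constant sheaf.
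\end{lemma}

\begin{proof}
Choose $\Gamma=H(\Q)\cap K$ as in (a), and a number field $k$ over which everything is defined and $Y_\Gamma$ has a special point $y$. We may assume that $\F$ is irreducible on $Y_{\Gamma,k}$. It is then geometrically semisimple, so its monodromy contains an irreducible algebraic representation of $H$. Extend this to a representation $V$ of $G$.

The sheaf $\F(V)$ is geometrically irreducible. Hence $M=\Hom_{Y_{\Gamma,\Qb}}(\F(V),\F)$ is a nonzero representation of $\Gal_k$, and the evaluation map $M\otimes\F(V)\to\F$ is injective. As $\F$ is irreducible, this map is an isomorphism. So $M$ is a direct summand of $\F_y\otimes\F(V)_y^\vee$, which is in $\Pur$.
\end{proof}

\subsection{The Baily--Borel compactification}\label{ss:BB}

Let $Y^*$ be the Baily--Borel compactification of an arithmetic variety $Y$. We recall its structure from \cite[\S\S6, 7, 12]{P1}. It is a finite union of strata, namely $Y$ and the boundary strata. Each boundary stratum is an arithmetic variety of smaller dimension. It is again of type $ABC$, because its Dynkin diagram is a subdiagram of that of $H$. If $S$ is a stratum and $S'\to S$ is a covering, then $S'\to Y^*$ extends to a finite morphism $S'^*\to Y^*$. This morphism maps each stratum onto a stratum by a covering.

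We use the following theorem of Pink \cite[Theorems 4.2.1 and 5.3.1]{P2}. Let $G$ be as in \ref{ss:data}, let $V$ be an algebraic representation of $G$, and let $j:\Sh_K\to\Sh_K^*$ be the inclusion. Let $S$ be a boundary stratum, attached to a parabolic subgroup with unipotent radical $W$. On the boundary Shimura variety that covers $S$, the sheaf $R^nj_*\F(V)$ becomes the automorphic sheaf attached to the algebraic representation
\[\bigoplus_{a+b=n}H^a(\Gamma_L,H^b(\mathrm{Lie}\,W,V)),\]
where $\Gamma_L$ is an arithmetic subgroup of the linear part of the Levi quotient. In particular, its restriction to $S$ is good.

We call a bounded constructible complex on a union of strata \emph{good} if its cohomology sheaves are lisse and good on each stratum. Good complexes form a triangulated category, stable under direct summands and under the usual truncations. For $\F$ lisse on $Y$ and $d=\dim Y$, we put $IC(\F)=(j_{!*}\F[d])[-d]$ and $IH^i(Y^*,\F)=H^i(Y^*,IC(\F))$.

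\begin{proposition}\label{prop:boundary}
If $\F$ is a good sheaf on $Y$, then $j_!\F$, $Rj_*\F$ and $IC(\F)$ are good complexes on $Y^*$.
\end{proposition}

\begin{proof}
This is clear for $j_!\F$.

Let $i:S\to Y^*$ be any stratum and $\mathcal G$ a good sheaf on $S$. We claim that $Ri_*\mathcal G$ is good. Choose a covering $f:S'\to S$ as in Lemma \ref{lem:structure}. Let $j':S'\to S'^*$ be the inclusion and $\bar f:S'^*\to Y^*$ the finite extension of $i\circ f$. As $\mathcal G$ is a direct summand of $f_*f^*\mathcal G$, the complex $Ri_*\mathcal G$ is a direct summand of $\bar f_*Rj'_*f^*\mathcal G$. Now $Rj'_*f^*\mathcal G$ is good, by Lemma \ref{lem:structure} and Pink's theorem. The functor $\bar f_*$ preserves goodness, since over each stratum it is a sum of direct images by coverings. This proves the claim, and with it the assertion about $Rj_*\F$.

Next let $u:U\to U'$ be an inclusion of open unions of strata, and let $C$ be a good complex on $U$. We show that $Ru_*C$ is good, by induction on the number of strata in the closed support of $C$. Let $S$ be a stratum that is open in this support, and let $i_U:S\to U$ be the inclusion. By the claim, $Ri_{U*}(C|_S)$ is good, and so is its image under $Ru_*$. The cone of $C\to Ri_{U*}(C|_S)$ is good and has smaller support, so the induction hypothesis applies to it.

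Finally, $IC(\F)$ is obtained from $\F$ by a succession of functors $Ru_*$ and truncations \cite[2.1.11]{BBD}.
\end{proof}

We also record the standard properties of intersection cohomology that hypothesis (a) of Proposition \ref{prop:criterion} requires.

\begin{lemma}\label{lem:geometric}
Let $\Sh_K$ be a Shimura variety of type $ABC$ and neat level, and let $\F(V)$ be an automorphic sheaf of weight $w$, with $V$ irreducible. Then $IH^i(\Sh_K^*,\F(V))$ is de Rham, and its Frobenius eigenvalues at almost all places have weight $i+w$.
\end{lemma}

\begin{proof}
We may work on one geometric component. Finite direct images commute with intermediate extension, so we may also pass to a covering $Y_\Gamma$. As $\F(V)$ is geometrically irreducible, Lemma \ref{lem:structure} allows us to write it as $M\otimes\F(V')$, where $M$ is a character in $\Pur$ and $V'$ is an irreducible representation of the auxiliary group. It suffices to treat $\F(V')$, whose weight we call $w'$.

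The auxiliary datum is a product of data of Hodge type. So $\F(V')$ is a direct summand of $R^af_*\Ql(b)$ for an abelian scheme $f:\mathcal A\to Y_\Gamma$, with $a-2b=w'$. Extend $f$ to a morphism $\bar f:\bar{\mathcal A}\to Y_\Gamma^*$, with $\bar{\mathcal A}$ smooth and projective.

By the decomposition theorem, the perverse Leray spectral sequence of $\bar f$ degenerates, and the perverse cohomology sheaves of $R\bar f_*\Ql$ split according to their supports. This splitting is canonical, so it is defined over the ground field. Hence $IH^i(Y_\Gamma^*,\F(V'))$ is a subquotient of $H^{i+a}(\bar{\mathcal A},\Ql)(b)$. The lemma now follows from the de Rham comparison theorem and the Weil conjectures.
\end{proof}

\section{Auxiliary Galois representations}\label{s:galois}

In this section we attach to a cohomological automorphic representation a Galois representation in $\Pur$ that controls its Satake parameters modulo the centre. We write $c(\pi_v)$ for the Satake parameter of an unramified representation $\pi_v$.

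\subsection{General linear groups}

Let $E$ be a totally imaginary quadratic extension of a totally real field $F$, with nontrivial automorphism $\theta$. An automorphic representation $\Pi$ of $\GL_N(\A_E)$ has an infinitesimal character at each embedding $E\to\C$, which is a multiset of $N$ complex numbers. We call $\Pi$ \emph{regular algebraic} if each of these multisets consists of distinct elements of $\frac{N-1}2+\Z$.

The following theorem completes the work of Clozel, Kottwitz, Harris--Taylor, Taylor--Yoshida, Shin, Chenevier--Harris and Barnet-Lamb--Gee--Geraghty--Taylor.

\begin{theorem}[Caraiani \cite{C1,C2}]\label{th:caraiani}
Let $\tau$ be a regular algebraic cuspidal representation of $\GL_n(\A_E)$ with $\tau^\theta\simeq\tau^\vee$. There is a semisimple representation of $\Gal_E$, everywhere pure of weight $n-1$, whose Frobenius eigenvalues at almost all places $u$ are the eigenvalues of $q_u^{(n-1)/2}c(\tau_u)$.
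\end{theorem}

\begin{corollary}\label{cor:isobaric}
Let $\Pi$ be a regular algebraic isobaric automorphic representation of $\GL_N(\A_E)$. Assume that $\Pi^\theta$, $\Pi^\vee$ and the complex conjugate $\overline\Pi$ have the same Satake parameters almost everywhere. Then there is a semisimple representation $\rho_\Pi\in\Pur$ of $\Gal_E$ whose Frobenius eigenvalues at almost all $u$ are the eigenvalues of $q_u^{(N-1)/2}c(\Pi_u)$.
\end{corollary}

\begin{proof}
Write $\Pi=\boxplus_j\tau_j|\cdot|^{s_j}$, with $\tau_j$ unitary cuspidal on $\GL_{n_j}$ and $s_j$ real. By \cite{JS}, the multiset of pairs $(\tau_j,s_j)$ is stable under both
\[(\tau,s)\mapsto(\tau^{\theta\vee},-s)\qquad\text{and}\qquad(\tau,s)\mapsto(\overline\tau^\vee,-s)=(\tau,-s).\]
So if $(\tau,s)$ occurs, then $(\tau^{\theta\vee},s)$ occurs too.

Let $A_\iota$ be the infinitesimal character of $\tau$ at an embedding $\iota$. It consists of real numbers, and $\tau$ is unitary, so $A_{\iota\theta}=-A_\iota$. Hence $\tau^{\theta\vee}$ has the same infinitesimal characters as $\tau$. Since $\Pi$ is regular, this forces $\tau^{\theta\vee}\simeq\tau$.

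Put $t_j=s_j+(n_j-N)/2$. Then $\tau_j|\cdot|^{t_j}$ is regular algebraic, and the relation $A_{\iota\theta}=-A_\iota$ gives $2t_j\in\Z$. If $t_j\in\Z$, put $\eta_j=1$. Otherwise, let $\eta_j$ be a unitary Hecke character of $E$ extending the quadratic character of $\A_F^\times$ attached to $E$. In both cases $\tau_j\otimes\eta_j$ satisfies the hypotheses of Theorem \ref{th:caraiani}, and $\eta_j^{-1}|\cdot|^{t_j}$ is an algebraic Hecke character. Twist the Galois representation of $\tau_j\otimes\eta_j$ by the corresponding $\ell$-adic character, and take the direct sum over $j$.
\end{proof}

\subsection{The groups of types $A$, $B$ and $C$}\label{ss:transfer}

Let $\pi$ be an automorphic representation of a classical group or of a general spin group. A \emph{weak lift} of $\pi$ is an isobaric automorphic representation of a general linear group whose Satake parameters almost everywhere, and whose infinitesimal characters, are the images of those of $\pi$ under the standard representation of the dual group. For a unitary group we use the standard base change to $E$.

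\begin{theorem}[Shin \cite{Sh}, following Arthur \cite{A2}]\label{th:shin}
Every discrete automorphic representation of an inner form of a symplectic group, or of a quasi-split unitary group, has a weak lift.
\end{theorem}

The only hypothesis in \cite{Sh} is the twisted weighted fundamental lemma, which is now supplied by \cite{HD}.

Assume now that $H$ is $\Q$-simple, and let $G$, $H^\flat$, $F$ and $E$ be as in \ref{ss:data}. Let $k$ be a finite Galois extension of $\Q$ that contains $E$ and splits $G$. It contains the reflex field.

\begin{proposition}\label{prop:rho}
Let $\pi$ be a discrete automorphic representation of $G(\A)$. Assume that $\pi_\infty\otimes V$ has nonzero $(\mathfrak g,K_\infty)$-cohomology for some irreducible algebraic representation $V$. Then there is a semisimple representation $\rho\in\Pur$ of $\Gal_\Q$ with the following property. For almost all primes $p$ that split completely in $k$, and for every root $\alpha$ of $\widehat G$, the number $\alpha(c(\pi_p))$ is an eigenvalue of $\Frob_p$ on $\End(\rho)$.
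\end{proposition}

\begin{proof}
Restrict the automorphic forms in $\pi$ to $H^\flat(\A_F)$. The restrictions are square-integrable, since at each level the map between the arithmetic quotients is finite modulo the centre. They generate a nonzero subspace of the discrete spectrum. Let $\pi^\flat$ be an irreducible constituent of it. Almost everywhere, the Satake parameters of $\pi^\flat$ are the images of those of $\pi$. Its infinitesimal character is that of $V^\vee$, and the centre of $H(\R)$ acts on it as on $V^\vee$.

We construct a representation $\Pi$ of $\GL_N(\A_E)$ to which Corollary \ref{cor:isobaric} applies. In each case the relation between $\Pi^\vee$ and $\overline\Pi$ holds because $\Pi$ comes from a unitary representation.

\emph{Type $A$.} Let $\Pi$ be a weak lift of $\pi^\flat$. It is conjugate self-dual. Its infinitesimal characters are those of algebraic representations of $\GL_N$, so it is regular algebraic.

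\emph{Type $C_n$.} A weak lift of $\pi^\flat$ to $\GL_{2n+1}(\A_F)$ is self-dual. Its infinitesimal characters have the form $\{0,\pm a_1,\dots,\pm a_n\}$, with integers $a_1>\dots>a_n>0$. Let $\Pi$ be its base change to $E$ \cite{AC}.

\emph{Type $B_n$.} Here $H^\flat$ is a spin group. At a real place $v$ of $F$, the infinitesimal character of $\pi^\flat$ is given by numbers $a_1>\dots>a_n>0$, which are either all in $\Z$ or all in $\frac12+\Z$. The nontrivial central element of $H^\flat(F_v)$ acts by $(-1)^{2a_1+1}$.

By Lemmas \ref{lem:extension} and \ref{lem:gspin}, $\pi^\flat$ extends to a discrete representation of the general spin group, with a unitary central character $\omega$, and this representation has a weak lift $\Pi_F$ to $\GL_{2n}(\A_F)$. We have $\Pi_F^\vee\simeq\Pi_F\otimes\omega^{-1}$. Write $\omega_v(x)=x^{2t}$ for $x>0$. Then the infinitesimal character of $\Pi_F$ at $v$ is $\{t\pm a_i\}$.

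Choose a unitary Hecke character $\chi$ of $E$ whose restriction to $\A_F^\times$ is $\omega^{-1}$. Let $\Pi$ be the twist by $\chi$ of the base change of $\Pi_F$ to $E$. Since $\chi\chi^\theta=\omega^{-1}\circ N_{E/F}$, it is conjugate self-dual. At the place above $v$ we have $\chi(z)=z^{m-t}\bar z^{-m-t}$, where $m\in\frac12\Z$ and
\[(-1)^{2m}=\omega_v(-1)=(-1)^{2a_1+1}.\]
So the infinitesimal characters of $\Pi$ there are $\{m\pm a_i\}$ and $\{-m\pm a_i\}$. Each consists of distinct elements of $\frac12+\Z$, and $\Pi$ is regular algebraic.

In all cases, let $\rho$ be the representation of $\Gal_\Q$ induced from $\rho_\Pi$. It is semisimple and belongs to $\Pur$. If $p$ splits completely in $k$, the eigenvalues of $\rho(\Frob_p)$ are those of the $\rho_\Pi(\Frob_u)$, for $u\mid p$. A root of $\widehat G$ is a root of the factor attached to one place of $F$ above $p$. Every root of $\GL_N$, $\mathrm{SO}_{2n+1}$ or $\GSp_{2n}$ is a quotient of two weights of the standard representation. Hence $\alpha(c(\pi_p))$ is a quotient of two eigenvalues of some $\rho_\Pi(\Frob_u)$. The twists by $\chi$ and by powers of $p$ cancel in this quotient.
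\end{proof}

\section{Purity of the cohomology}\label{s:main}

\subsection{The congruence relation}

In this subsection and the next, $G$ and $k$ are as in Proposition \ref{prop:rho}, and $d=\dim X$. Let $r_\mu$ be the irreducible representation of $\widehat G$ attached to the Shimura datum. Let $p\neq\ell$ be a prime that splits completely in $k$, and let $K_p\subset G(\Q_p)$ be hyperspecial. The \emph{Hecke polynomial} $h_p$ is the monic polynomial, with coefficients in the spherical Hecke algebra at $p$, whose value at a Satake parameter $c$ is
\[h_{p,c}(T)=\det\bigl(T-p^{d/2}r_\mu(c)\bigr).\]
The various conventions differ by replacing $c$, $r_\mu$ or the Frobenius by its inverse or dual, and by a power of $p$. We shall only use the set of quotients of two roots of $h_{p,c}$, which is the same for all of them.

\begin{theorem}[{\cite[\S1.4]{DHKZ}}]\label{th:ES}
Let $\Lambda$ be a $\Z/\ell^n\Z$-algebra containing $\sqrt p$, and let $K=K_pK^p$ with $K^p$ sufficiently small. Then $h_p(\Frob_p)=0$ on $H^*(\Sh_K,\Lambda)$.
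\end{theorem}

The reference treats all data of abelian type such that $\ell$ does not divide the number of components of the centre; our centre is connected. Earlier cases are in \cite{FC}, \cite{Le1} and \cite{W}.

\begin{corollary}\label{cor:ES}
Let $K=K_pK^p$ be neat, and let $V$ be an algebraic representation of $G$. Then $h_p(\Frob_p)$ is nilpotent on $H^*(\Sh_K,\F(V))$.
\end{corollary}

\begin{proof}
We may shrink $K^p$, so we assume that it is sufficiently small and that $K=K_\ell K^\ell$. Choose a finite extension of $\Q_\ell$ that contains $\sqrt p$ and over which $V$ is defined. Let $\mathcal O$ be its ring of integers and $V_{\mathcal O}$ a $K_\ell$-stable lattice.

For $n\geq1$, let $K'=K'_\ell K^\ell$, where $K'_\ell$ is the kernel of the action of $K_\ell$ on $V_{\mathcal O}/\ell^n$. The Hochschild--Serre spectral sequence
\[H^a\bigl(K/K',H^b(\Sh_{K'},\mathcal O/\ell^n)\otimes V_{\mathcal O}/\ell^n\bigr)\Longrightarrow H^{a+b}(\Sh_K,\F(V_{\mathcal O}/\ell^n))\]
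is equivariant for the Galois group and for the Hecke operators at $p$. The operator $h_p(\Frob_p)$ kills the left side, which vanishes unless $0\leq b\leq2d$. So its $(2d+1)$-th power kills the right side. This exponent does not depend on $n$, and we can pass to the limit.
\end{proof}

\subsection{Interior cohomology}

We write $H^i_!$ for the image of $H^i_c$ in $H^i$.

\begin{proposition}\label{prop:interior}
For $K$ neat and $V$ irreducible, $H^i_!(\Sh_K,\F(V))$ is in $\Pur$.
\end{proposition}

\begin{proof}
The spherical Hecke algebras at the primes outside a suitable finite set act on this space. They commute with each other and with $\Gal_k$. Let $\sigma$ be the semisimplification, as a representation of $\Gal_k$, of a generalized eigenspace for this action. It suffices to prove that $\sigma\in\Pur$.

The map $H^i_c\to H^i$ factors through intersection cohomology. By Lemma \ref{lem:geometric}, $\sigma$ satisfies hypothesis (a) of Proposition \ref{prop:criterion}.

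Over $\C$, the same map factors Hecke-equivariantly through $L^2$-cohomology. By Borel--Casselman \cite{BC}, the latter is the $(\mathfrak g,K_\infty)$-cohomology of the discrete spectrum with coefficients in $V$. So our system of Hecke eigenvalues belongs to a representation $\pi$ as in Proposition \ref{prop:rho}. Let $\rho$ be the Galois representation given by that proposition.

Since $r_\mu$ is irreducible, there is an integer $m\geq1$ such that the difference of any two of its weights is a sum of at most $m$ roots of $\widehat G$. Let $v$ be a place of $k$ of degree one, above a sufficiently large prime $p$. Then $p$ splits completely in $k$. By Corollary \ref{cor:ES}, the eigenvalues of $\sigma(\Frob_v)$ are roots of $h_{p,c(\pi_p)}$. So a quotient of two of them is a product of at most $m$ numbers $\alpha(c(\pi_p))$, where $\alpha$ is a root of $\widehat G$. Each of these numbers is an eigenvalue of $\Frob_v$ on $\End(\rho)$, and so is $1$. The quotient is therefore an eigenvalue of $\Frob_v$ on $\End(\rho)^{\otimes m}$.

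The places of degree one have density one. The restriction of $\End(\rho)^{\otimes m}$ to $\Gal_k$ is semisimple and belongs to $\Pur$. So Proposition \ref{prop:criterion} applies, and $\sigma$ is everywhere pure.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:good}
Let $Y$ be an arithmetic variety of type $ABC$, and let $C$ be a good complex on $Y^*$. Then $H^i(Y^*,C)\in\Pur$ for every $i$. In particular, $H^i_c(Y,\F)\in\Pur$ for every good sheaf $\F$.
\end{theorem}

\begin{proof}
We use induction on $\dim Y$. If $Y$ is a point, the assertion is condition (b) of Definition \ref{def:good}. Assume that $\dim Y>0$, and put $\partial Y=Y^*-Y$. By the induction hypothesis, the excision sequences and the hypercohomology spectral sequence, every good complex on $\partial Y$ has its cohomology in $\Pur$. It is therefore enough to prove that $H^i_c(Y,\F)\in\Pur$ for every good sheaf $\F$.

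This group is a direct summand of the corresponding group for any covering. By Lemma \ref{lem:structure}, we may assume that $Y=Y_\Gamma$ is the neutral component of $\Sh_K(G,X)$, for the auxiliary datum of \ref{ss:data}, and that $\F=\F(V)$ with $V$ irreducible.

If $H$ is not $\Q$-simple, we may shrink $K$ to a product. Then $Y$ is a product of arithmetic varieties of smaller dimension, and $\F(V)$ is an external tensor product. The K\"unneth formula and the induction hypothesis give the result.

If $H$ is $\Q$-simple, consider the exact sequence
\[H^{i-1}(\partial Y,Rj_*\F(V))\longrightarrow H^i_c(Y,\F(V))\longrightarrow H^i_!(Y,\F(V))\longrightarrow0.\]
The first term is in $\Pur$, because $Rj_*\F(V)$ is good (Proposition \ref{prop:boundary}). The last term is a direct summand of $H^i_!(\Sh_K,\F(V))$, so it is in $\Pur$ by Proposition \ref{prop:interior}.
\end{proof}

\begin{theorem}\label{th:main}
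Let $(G,X)$ be any Shimura datum of type $ABC$, let $K$ be neat, and let $V$ be an irreducible algebraic representation of $G^c$. Let $w$ be the weight of $\F(V)$. Then, for every $i$:
\begin{enumerate}
\item[(i)] $IH^i(\Sh_K^*,\F(V))$ is everywhere pure of weight $i+w$;
\item[(ii)] $H^i_c(\Sh_K,\F(V))$ and $H^i(\Sh_K,\F(V))$ are in $\Pur$.
\end{enumerate}
\end{theorem}

\begin{proof}
The geometric components of $\Sh_K$ are arithmetic varieties, and $\F(V)$ is good on each of them. By Proposition \ref{prop:boundary}, Theorem \ref{th:good} and Lemma \ref{lem:P}(ii), all three groups are in $\Pur$. Point (i) then follows from Lemma \ref{lem:geometric} and Lemma \ref{lem:P}(iv).
\end{proof}

\begin{remark}\label{rem:siegel}
For a Siegel modular variety, the induction meets only the groups $\GSp_{2m}$. For these groups, the congruence relation with automorphic coefficients is due to Faltings and Chai \cite[Chapter VII]{FC}. Theorem \ref{th:shin} can be replaced by \cite[Theorem 1]{CFK}, as in the first paragraph of the proof of Lemma \ref{lem:gspin}. So this case uses neither \cite{DHKZ} nor \cite{HD}.
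\end{remark}

\begin{remark}\label{rem:D}
In type $D_n$ with constant coefficients, the infinitesimal character of a weak lift is $\{\pm(n-1),\dots,\pm1,0,0\}$. It is not regular, so Theorem \ref{th:caraiani} does not apply, and we do not know how to prove the purity of $\rho$.
\end{remark}

\section{Applications}\label{applications}\label{s:appl}

\subsection{Smooth projective varieties}

We say that a mixed Shimura datum, in the sense of \cite{P1}, is of type $ABC$ if its pure quotient is.

\begin{corollary}\label{cor:toroidal}
Let $Z$ be a smooth projective toroidal compactification of a mixed Shimura variety of type $ABC$ and neat level. (This includes pure Shimura varieties, compact or not.) Then $H^i(Z,\Ql)$ is everywhere pure of weight $i$.
\end{corollary}

\begin{proof}
First let $\mathcal M$ be any mixed Shimura variety of type $ABC$. We show that $H^*_c(\mathcal M,\Ql)\in\Pur$. We may shrink the level. Then each component of $\mathcal M$ is a torsor under a torus over an abelian scheme $\mathcal A\to Y$, where $Y$ is an arithmetic variety of type $ABC$ \cite[\S\S3, 11]{P1}. The Tate module of $\mathcal A$ is an automorphic sheaf, and we may assume that the torus is split.

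Let $f$ be the projection of this component to $Y$. By the Leray spectral sequence, $R^bf_!\Ql$ is a successive extension of lisse subquotients of sums of Tate twists of the sheaves $\bigwedge^aR^1(\mathcal A/Y)$. Hence it is good. Theorem \ref{th:good} shows that each $H^a_c(Y,R^bf_!\Ql)$ is in $\Pur$, and therefore so is $H^*_c(\mathcal M,\Ql)$.

Now $Z$ has a finite stratification, defined over $\Qb$, whose strata are quotients by finite groups of mixed Shimura varieties \cite[\S\S7, 12]{P1}. Their pure quotients are the original pure datum or its boundary data, so they are of type $ABC$. Thus $H^i(Z,\Ql)\in\Pur$. Since $Z$ is smooth and projective, $H^i(Z,\Ql)$ is de Rham and has weight $i$ at the places of good reduction. We conclude by Lemma \ref{lem:P}(iv).
\end{proof}

\begin{corollary}
Let $Z$ be as above, defined over a number field $k$, and put $M=H^{2r-1}(Z,\Q_\ell(r))$. Then $H^*(k_v,M)=0$ for every finite place $v\nmid\ell$, and $H^1_f(k_v,M)=H^1_g(k_v,M)$ for every $v\mid\ell$.
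\end{corollary}

\begin{proof}
Both $M$ and $M^\vee(1)$ are everywhere pure of weight $-1$. So the Frobenius eigenvalues on the kernel of $N$ have weights $\leq-1$, and none of them is $1$. For $v\nmid\ell$, this gives $H^0=0$, then $H^2=0$ by local duality, and $H^1=0$ by the Euler characteristic formula. For $v\mid\ell$, the quotient $H^1_g/H^1_f$ is dual to $D_{cris}(M^\vee(1))^{\varphi=1}$ \cite[\S3]{BK}, which is zero.
\end{proof}

\subsection{Local factors at bad places}

For a de Rham representation $M$ and a finite place $v$, let $L_v(s,M)$ be the local factor of $\WD_v(M)=(r,N)$. It is the inverse of the determinant of $1-q_v^{-s}r(\Phi)$ on the inertia invariants in the kernel of $N$.

\begin{corollary}\label{cor:factors}
In the situation of Theorem \ref{th:main}, let $M$ be a Galois-stable direct summand of $IH^i(\Sh_K^*,\F(V))$, for instance a Hecke-isotypic component. Let $v$ be any finite place.
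\begin{enumerate}
\item[(i)] The Frobenius semisimplification of $\WD_v(M)$ is determined by the semisimplification of $r$.
\item[(ii)] We have $L_v(s,M)=L_v(s,M^{ss})$, where $M^{ss}$ is the semisimplification of the global representation $M$.
\item[(iii)] The poles of $L_v(s,M)$ lie on the lines $\mathrm{Re}(s)=(i+w-m)/2$, for integers $m\geq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The representation $M$ is everywhere pure of weight $i+w$, which gives (i) by \ref{ss:pure}. So is $M^{ss}$, because $M\in\Pur$. The representations $r$ attached to $M$ and $M^{ss}$ have the same semisimplification, which gives (ii). Point (iii) holds because the kernel of $N$ has weights $\leq i+w$.
\end{proof}

Point (i) is the passage from semisimple to true local factors proposed in \cite{R}. For Siegel modular varieties, the formula of \cite{M} gives the traces of large powers of Frobenius and of Hecke operators on the alternating sum of the $IH^i$, at almost all primes. The weights separate the degrees, so these traces determine $M^{ss}$ for every isotypic component $M$. By (ii), they determine its local factor at every prime.

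\section{Appendix: two lemmas on general spin groups}

This appendix contains the lemmas used in type $B$ in the proof of Proposition \ref{prop:rho}. Let $H$ be the spin group of a quadratic space of dimension $2n+1$ over a number field $F$. Let $\widetilde H$ be the general spin group, with centre $Z=\mathbb G_m$ and dual group $\GSp_{2n}$. The spinor norm $\nu:\widetilde H\to\mathbb G_m$ has kernel $H$ and satisfies $\nu(z)=z^2$ on $Z$.

\subsection{Extension}

The first lemma is of a well-known kind.

\begin{lemma}\label{lem:extension}
Let $\pi$ be a discrete automorphic representation of $H(\A_F)$. There is a discrete automorphic representation $\widetilde\pi$ of $\widetilde H(\A_F)$ such that:
\begin{enumerate}
\item[(i)] its central character $\omega$ is unitary and extends that of $\pi$;
\item[(ii)] its Satake parameters almost everywhere, and its infinitesimal character, map to those of $\pi$.
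\end{enumerate}
\end{lemma}

\begin{proof}
The central character of $\pi$ is a character of the compact group $\mu_2(F)\backslash\mu_2(\A_F)$. Extend it to a unitary Hecke character $\omega$. Let $\phi\neq0$ be an automorphic form in $\pi$, and let $\widetilde K$ be a compact open subgroup of the finite adelic points of $\widetilde H$. Put
\[\widetilde\phi(\gamma zh\kappa)=\omega(z)\phi(h)\qquad\bigl(\gamma\in\widetilde H(F),\ z\in Z(\A_F),\ h\in H(\A_F),\ \kappa\in\widetilde K\bigr),\]
and put $\widetilde\phi=0$ outside this open set.

This is well defined if $\widetilde K$ is small enough at the places of a large enough finite set $\Sigma$. Indeed, suppose that $\gamma\in\widetilde H(F)$ lies in $Z(\A_F)H(\A_F)\widetilde K$. Then $\nu(\gamma)$ has even valuation everywhere and is a square at the places of $\Sigma$. Only finitely many square classes have even valuation everywhere, so $\nu(\gamma)$ is a square if $\Sigma$ is large. Hence $\gamma\in Z(F)H(F)$. Moreover, an element of $\widetilde K\cap Z(\A_F)H(\A_F)$ is a product $zh$, where $z$ and $h$ are integral everywhere and close to $1$ at $\Sigma$. Then $\omega(z)=1$ and $h$ fixes $\phi$.

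The function $\widetilde\phi$ is a nonzero automorphic form, square-integrable modulo the centre. It has the same eigenvalues as $\phi$ for the centre of the enveloping algebra of $H$. The same holds for the spherical Hecke algebra of $H(F_v)$ at almost all $v$, because conjugation by $\widetilde H(\mathcal O_v)$ preserves each double coset of $H(\mathcal O_v)$. We take for $\widetilde\pi$ any irreducible constituent of the discrete spectrum to which $\widetilde\phi$ has a nonzero projection.
\end{proof}

\subsection{Transfer}

The trace formula argument below is the one used for classical groups in \cite[Chapter 3]{A2} and \cite{Sh}.

\begin{lemma}\label{lem:gspin}
Let $\widetilde\pi$ be a discrete automorphic representation of $\widetilde H(\A_F)$ with regular infinitesimal character. Then $\widetilde\pi$ has a weak lift to $\GL_{2n}(\A_F)$.
\end{lemma}

\begin{proof}
We first show that every automorphic representation of a \emph{split} group $\GSpin_{2m+1}$ has a weak lift. Cai, Friedberg and Kaplan \cite[Theorem 1]{CFK} prove that a unitary cuspidal representation of a split symplectic or general spin group has an automorphic lift to the general linear group, compatible at all infinite places and all unramified places. By \cite{La}, any automorphic representation is a subquotient of a representation induced from a cuspidal representation of a Levi subgroup $\prod_i\GL_{m_i}\times\GSpin_{2m'+1}$. Lift the last factor, after twisting it to be unitary, and undo the twist. Then form the isobaric sum of the cuspidal support of this lift, of the $\GL_{m_i}$-factors, and of their duals twisted by the central character. This is a weak lift. The same argument applies to $\Sp_{2m}$.

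Now consider the split groups $G'$ whose dual group has the form
\[\widehat G'=\Bigl\{(g_i)\in\prod_i\GSp_{2n_i}\ :\ \text{the multipliers of the $g_i$ are equal}\Bigr\}\subset\GSp_{2n},\qquad\sum_in_i=n.\]
The derived group of $\widehat G'$ is simply connected, so the centralizers of its semisimple elements are connected. It follows that the elliptic endoscopic groups of $\widetilde H$, or of such a $G'$, are again groups in this family, with the evident embeddings of $L$-groups.

Let $J$ be $\widetilde H$ or a group in the family. Let $c$ be a family of Satake parameters for $J$, given at almost all places, and let $\zeta$ be an infinitesimal character. Let $I^J_{c,\zeta}$ be the corresponding component of the discrete part of the trace formula. The stabilization of the trace formula (\cite{A1}, \cite{MW}, completed by \cite{HD}), separated according to $(c,\zeta)$ as in \cite[\S3.3]{A2}, reads
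\[I^J_{c,\zeta}(f)=\sum_{G'}\iota(J,G')\sum_{(c',\zeta')\mapsto(c,\zeta)}S^{G'}_{c',\zeta'}(f^{G'}).\]
Here $G'$ runs over the elliptic endoscopic groups of $J$. If $J$ is split, the term $G'=J$ is $S^J_{c,\zeta}(f)$, and the other groups $G'$ have smaller dimension.

If $\zeta$ is regular, then $I^J_{c,\zeta}$ is the trace on the $(c,\zeta)$-part of the discrete spectrum. Indeed, a contribution from a proper Levi subgroup would require $\zeta$ to be fixed by a nontrivial element of the Weyl group.

Let $(c,\zeta)$ be the invariants of $\widetilde\pi$. Then $I^{\widetilde H}_{c,\zeta}\neq0$. So there is a group $G'$ in the family such that $S^{G'}_{c',\zeta'}\neq0$ for some $(c',\zeta')$ mapping to $(c,\zeta)$. Choose $G'$ of minimal dimension. The formula for $J=G'$ then gives $I^{G'}_{c',\zeta'}=S^{G'}_{c',\zeta'}\neq0$. As $\zeta'$ is regular, $G'$ has a discrete automorphic representation with invariants $(c',\zeta')$.

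The group $G'$ is the quotient of $\prod_i\GSpin_{2n_i+1}$ by a split central torus. Pull this representation back to the product, and lift each factor by the first paragraph. The isobaric sum of these lifts is a weak lift of $\widetilde\pi$.
\end{proof}

\end{document}
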